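\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{maintheorem}{MAIN THEOREM}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\def\cH{\mathcal H}
\def\fS{\mathfrak S}
\def\eps{\varepsilon}
\def\iP{1_{\mathcal P}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{Polignac's Conjecture for Almost All Multiples of a Fixed Integer, Limit Points of Prime Gaps, and the Elliott--Halberstam Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Assume the Elliott--Halberstam conjecture for the primes and for the M\"obius function. We prove that there is an integer $q$ such that almost every multiple of $q$ is the difference of two consecutive primes infinitely often, even along arbitrarily long arithmetic progressions. Under the same hypothesis, every nonnegative number is a limit point of $(p_{n+1}-p_n)/f(n)$, for every slowly oscillating $f(n)\le\log n$ tending to infinity. For differences of primes which need not be consecutive, the conjecture for the primes alone gives almost all multiples of $q$ infinitely often.
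\end{abstract}

\section{Introduction}

Write $p_n$ for the $n$th prime, $\mathcal P$ for the set of primes, and $d_n=p_{n+1}-p_n$. De Polignac conjectured in 1849 that $d_n$ takes each positive even value infinitely often. Immediately after Zhang \cite{Z} had shown that some value is taken infinitely often, Pintz proved the following.

\begin{known}[\cite{P}]\label{A}
The numbers which equal $d_n$ for infinitely many $n$ have positive lower density, and the gaps between them are bounded.
\end{known}

A finite set of integers is \emph{admissible} if it misses a residue class modulo every prime. Results such as Theorem~\ref{A} rest on the statement DHL$(k,2)$, that every admissible $k$-tuple has infinitely many translates containing two primes.

\begin{known}[\cite{M,Pol}]
{\rm DHL}$(k,2)$ holds for $k=50$. It holds for $k=5$ under the Elliott--Halberstam conjecture {\rm(EH)}, and for $k=3$ under the generalized form of that conjecture.
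\end{known}

The unconditional bound for small gaps has since been improved; see for example \cite{S}. However, no value of $k\ge3$ leads by itself to Polignac's conjecture for most multiples of some integer. The even $h$ for which the fractional part of $h\sqrt2$ lies in $(1/3,2/3)$ make up a third of the multiples of every even number. Yet no three integers have all their differences in this set.

The primes have \emph{level} $\vartheta$ if for all $A,\eps>0$
\begin{equation}\label{EH}
\sum_{r\le X^{\vartheta-\eps}}\max_{(a,r)=1}\Bigl|\sum_{\substack{p\le X\\ p\equiv a\,(r)}}\log p-\frac X{\varphi(r)}\Bigr|\ll_{A,\eps}\frac X{(\log X)^A}.
\end{equation}
EH says that $\vartheta=1$ is allowed. We write $\mathrm H(\vartheta)$ for the hypothesis that \eqref{EH} holds together with its analogue
\begin{equation}\label{EHmu}
\sum_{r\le X^{\vartheta-\eps}}\max_{a\bmod r}\Bigl|\sum_{\substack{n\le X\\ n\equiv a\,(r)}}\mu(n)\Bigr|\ll_{A,\eps}\frac X{(\log X)^A}.
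\end{equation}
Nothing is assumed about correlations such as $\Lambda(n)\mu(n+h)$, in contrast with the approach to twin primes in \cite{MV}.

Our aim is to show that $\mathrm H(1)$ gives Polignac's conjecture for almost all multiples of a fixed integer. All our theorems are conditional: we have not been able to prove any of them with the level of distribution known at present.

\section{Background of the problems. Statement of the results}

\subsection{Polignac numbers}

We use the terminology of \cite{P}.

\begin{definition}
A positive even $d$ is a \emph{Polignac number} if $d_n=d$ infinitely often. It is a \emph{weak Polignac number} if $p+d$ is prime for infinitely many primes $p$.
\end{definition}

Let $d^*(S)=\lim_{M\to\infty}\max_x|S\cap(x,x+M]|/M$ be the upper Banach density. ``Almost all'' will mean that the exceptional set $S$ has $d^*(S)=0$. In particular it has natural density zero.

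\begin{theorem}\label{T1}
Assume $\mathrm H(1)$. There is an integer $q$ such that almost all positive multiples of $q$ are Polignac numbers.
\end{theorem}

This follows from an explicit alternative, for which a level below $1$ suffices. For $m\ge2$ put
\begin{equation}\label{qm}
W_m=\prod_{p\le4\,m!+1}p,\qquad q_m=2\,m!\,W_m .
\end{equation}

\begin{theorem}\label{T2}
For each $m\ge2$ there is $\vartheta_m<1$ such that $\mathrm H(\vartheta_m)$ implies at least one of the following.
\begin{itemize}
\item[\rm(i)] The positive even numbers which are not Polignac numbers have upper Banach density at most $1/m$.
\item[\rm(ii)] Almost all positive multiples of $q_m$ are Polignac numbers.
\end{itemize}
\end{theorem}

\begin{theorem}\label{T3}
Assume only {\rm EH}. There is an integer $q$ such that almost all positive multiples of $q$ are weak Polignac numbers.
\end{theorem}

\subsection{Limit points of normalized gaps}

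Erd\H os conjectured that the limit points of $d_n/\log n$ fill $[0,\infty]$. Pintz \cite{P} showed that they contain an interval $[0,c]$. Banks, Freiberg and Maynard \cite{BFM} obtained asymptotically an eighth of the positive reals, and Merikoski \cite{Mer} a third. Very recently Lau proved the conjecture under EH.

\begin{known}[\cite{L}]\label{C}
Assume {\rm EH} and let $0\le a<b$. For all large $X$, a positive proportion of the $p_n\in(X,2X]$ satisfy $a<d_n/\log p_n<b$.
\end{known}

Gy\H ory asked what happens at smaller scales.

\begin{definition}
A positive function $f$ is \emph{slowly oscillating} if $f(n)/f(N)\to1$ as $N\to\infty$, uniformly for $N\le n\le2N$. The set of limit points of $d_n/f(n)$ is denoted by $J_f$.
\end{definition}

For the functions in the next theorem, Pintz \cite[Theorem 4]{P} proved that $J_f\supset[0,c_f]$ with an ineffective $c_f>0$.

\begin{theorem}\label{T4}
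Assume $\mathrm H(1)$. If $f$ is slowly oscillating, $f(n)\to\infty$ and $f(n)\le\log n$ for large $n$, then $J_f=[0,\infty]$.
\end{theorem}

\subsection{Arithmetic progressions of pairs of consecutive primes}

Pintz \cite[Theorem 6]{P} extended the Green--Tao theorem to pairs of consecutive primes $p,p+d$ for some value of $d$.

\begin{theorem}\label{T5}
Assume $\mathrm H(1)$. There is an integer $q$ such that, for almost all positive multiples $d$ of $q$, the set $\{p_n:d_n=d\}$ contains arbitrarily long arithmetic progressions.
\end{theorem}

\section{Preparations for the proofs}

We replace the complete graph implicit in DHL$(k,2)$ by a long odd cycle.

\begin{definition}
An \emph{$(\ell,k)$-cycle} is an admissible set $\cH$ of $K=k\ell$ positive integers, partitioned into sets $\cH_i$ $(i\bmod\ell)$ of $k$ elements each. A \emph{link} is a pair $\{h,h'\}$ with $h\in\cH_i$ and $h'\in\cH_{i+1}$ for some $i$. Its \emph{length} is $|h-h'|$.
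\end{definition}

Write $P^-(m)$ for the least prime factor of $m$.

\begin{maintheorem}
For each odd $\ell\ge3$ there are $\vartheta<1$, an integer $k$, and $\eta,c>0$ with the following property. Assume $\mathrm H(\vartheta)$, let $N$ be large, and let $\cH\subset[1,\eta\log N]$ be an $(\ell,k)$-cycle. Then at least $cN/(\log N)^K$ integers $n\in(N,2N]$ satisfy both of the following.
\begin{itemize}
\item[\rm(i)] $P^-(n+h)>n^c$ for all $h\in\cH$.
\item[\rm(ii)] $n+h$ and $n+h'$ are consecutive primes for some link $\{h,h'\}$.
\end{itemize}
\end{maintheorem}

The form of this statement is modelled on Pintz's DHL$^*(k,2)$. It is known from the work surrounding \cite{Pol} that the usual parity obstruction concerns bipartite graphs. Lau \cite{L}, in the work closest to ours, propagates parity around one particular odd configuration of intervals of length comparable with $\log N$. We need bounded shifts, and we need the $\cH_i$ to lie in an arbitrary order on the line. We obtain this from a Hilbert space argument, and that is where \eqref{EHmu} is used.

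\subsection{Divisor sums}

Put $L=\log N$ and $I=(N,N+NL^{-B}]$. The constant $B$ is chosen after all the other fixed data and is sufficiently large. For an admissible $K$-tuple $\cH\subset[1,L]$, occupying $\nu_p$ classes modulo $p$, let
\[
\fS(\cH)=\prod_p\fS_p,\quad \fS_p=\Bigl(1-\frac{\nu_p}p\Bigr)\Bigl(1-\frac1p\Bigr)^{-K},\qquad
\la V\ra=\frac{L^K}{\fS(\cH)|I|}\sum_{n\in I}V(n).
\]
We have $\fS_p\gg_K1$ and $\fS(\cH)\gg_K1$. Let $\sigma_0$ be the divisor function. By H\"older's inequality and Shiu's theorem \cite{Sh}, a fixed power of $\prod_h\sigma_0(n+h)$ has mean $\ll L^{O(1)}$ on $I$, with exponent independent of $B$. So errors bounded by $L^{-B}$ times such a power contribute $o(1)$ to $\la\,\cdot\,\ra$.

For a smooth real $F$ on $[0,\infty)$ with compact support, and for $\tau>0$, put
\[
\lambda_F(m)=\sum_{d\mid m}\mu(d)F\Bigl(\frac{\log d}L\Bigr),\qquad A_\tau(m)=\#\{p\mid m:\ p\le N^\tau\}.
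\]
A \emph{block} is a product $\lambda_{F_1}\cdots\lambda_{F_j}$ with $j\ge1$, possibly multiplied by one of $\mu^2$ and $A_\tau$. Its \emph{size} $s$ is $\sum_i\max\operatorname{supp}F_i$, increased by $\tau$ if $A_\tau$ is present. Finite linear combinations of blocks are also called blocks, and their size is the largest size that occurs.

\begin{lemma}\label{L1}
There are constants $c(D)$, linear in the block $D$, such that the following hold for fixed blocks $D_h$, uniformly in $\cH$.
\begin{itemize}
\item[\rm(a)] If $\sum_hs(D_h)<1$, then $\la\prod_{h\in\cH}D_h(n+h)\ra=\prod_hc(D_h)+o(1)$.
\item[\rm(b)] If \eqref{EH} holds and $\sum_hs(D_h)<\vartheta$, then one $D_h$ in {\rm(a)} may be $\iP$, with $c(\iP)=1$ and $s(\iP)=0$.
\item[\rm(c)] If \eqref{EHmu} holds, $\sum_hs(D_h)<\vartheta$ and $h_0\in\cH$, then $\la\mu(n+h_0)\prod_hD_h(n+h)\ra=o(1)$.
\end{itemize}
Moreover $c(\lambda_F\lambda_G)=\int_0^\infty F'G'$. For $D=\lambda_{F_1}\cdots\lambda_{F_j}$ we have $c(\mu^2D)=c(D)$ and $c(A_\tau D)=O_D(\tau)$, and replacing every $F_i(u)$ by $F_i(u/\delta)$ divides $c(D)$ by $\delta$.
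\end{lemma}

\begin{proof}
We follow the standard calculation in \cite[Lemma 4.1]{Pol}, and by linearity consider products only. Expand the divisor sums. Truncate $\mu^2(m)=\sum_{e^2\mid m}\mu(e)$ at a very small power of $N$. This changes both the sum and its expected main term by a relative amount that is a negative power of $N$.

Each choice of divisors confines $n$ to at most one class modulo their least common multiple $r$, and each $r$ arises at most $\sigma_0(r)^{O(1)}$ times. In case (a) the error is $O(1)$ for each class. In cases (b) and (c), Cauchy's inequality and the trivial bound remove the weight $\sigma_0(r)^{O(1)}$, and then \eqref{EH} or \eqref{EHmu} applies. In (b) we also use $\log p=L+O(L^{-B})$. The total error is $O_A(NL^{-A})$ for every $A$. This proves (c), where there is no main term.

For the main term, suppose first that no $A_\tau$ occurs. Fourier inversion for $e^uF(u)$ gives
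\[
F\Bigl(\frac{\log d}L\Bigr)=\int_{\mathbb R}\widehat F(\xi)d^{-z}\,d\xi,\qquad z=\frac{1+i\xi}L,
\]
with $\widehat F$ rapidly decreasing. Use one variable $\xi_{h,j}$ for each factor $\lambda_{F_{h,j}}$ of $D_h$. In case (a) the main term is $|I|\int\prod\widehat F_{h,j}(\xi_{h,j})\prod_pE_p\,d\xi$. Here $E_p$ is the mean over $n\bmod p^2$ of
\[
\prod_{h:\ p\mid n+h}\ \prod_j(1-p^{-z_{h,j}}),
\]
with the value replaced by $0$ if $p^2\mid n+h$ for some $h$ carrying $\mu^2$. Since $E_p=1+O(p^{-1-1/L})$, the product of the $E_p$ is $\ll L^{O(1)}$, and we may restrict to $|\xi|\le\sqrt L$.

Let $Z_p$ be the Euler factor at $p$ of
\[
Z=\prod_h\prod_{\Gamma\ne\emptyset}\zeta\Bigl(1+\sum_{j\in\Gamma}z_{h,j}\Bigr)^{(-1)^{|\Gamma|}},
\]
where $\Gamma$ runs over the nonempty sets of indices $j$ belonging to $h$. For $p>L$ the shifts are distinct modulo $p$, so $E_p/Z_p=1+O(p^{-2})$. For $p\le L$, comparison with $z=0$ gives $E_p/Z_p=\fS_p+O(L^{-1/2}p^{-1}\log p)$. Hence $\prod_pE_p=(1+o(1))\fS(\cH)Z$.

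Now $\zeta(1+z)\sim1/z$ and $\sum_{\Gamma\ne\emptyset}(-1)^{|\Gamma|}=-1$. Thus (a) holds with
\[
c(\lambda_{F_1}\cdots\lambda_{F_j})=\int\prod_{a\le j}\widehat F_a(\xi_a)\prod_{\Gamma\ne\emptyset}\Bigl(\sum_{a\in\Gamma}(1+i\xi_a)\Bigr)^{(-1)^{|\Gamma|+1}}d\xi .
\]
In case (b), with the prime at $h_0$, there is a factor $1/L$, the mean $E_p$ is conditional on $p\nmid n+h_0$, and $h_0$ is omitted from $Z$. At $z=0$ we again have $E_p/Z_p=\fS_p$, so the same calculation applies.

A factor $A_\tau$ at $h$ introduces a sum over $p\le N^\tau$, in which the condition $p\mid n+h$ is inserted in $E_p$. The primes $p\le L$ contribute a relative amount $O(L^{-1/2}\log L)$. The others multiply the integrand by
\[
\sum_{L<p\le N^\tau}\frac{1+O(1/p)}p\prod_j(1-p^{-z_{h,j}}).
\]
This is $O(\tau(1+|\xi|))$ and tends to $\int_0^\tau\prod_j(1-e^{-(1+i\xi_{h,j})t})\,dt/t$. The limit involves only the variables at $h$. Dominated convergence therefore gives (a) and (b), with $c(A_\tau D)=O_D(\tau)$.

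The value of $c(\lambda_F\lambda_G)$ follows from $1/w=\int_0^\infty e^{-wu}du$ with $w=2+i\xi_1+i\xi_2$. Finally, replacing each $F_i(u)$ by $F_i(u/\delta)$ amounts to replacing $L$ by $\delta L$ in the main term for $K=1$.
\end{proof}

\subsection{The primes and the parity of almost primes}

The next lemma is a pointwise form of the principle behind Bombieri's asymptotic sieve \cite{Bo}: at level $1$, only parity remains undetermined.

\begin{lemma}\label{L2}
For every $\eps\in(0,1)$ there are $\gamma\in(0,1/2)$ and $C>0$ with the following property. For every $\delta\in(0,1/20)$ there are blocks $\omega\ge0$, $R\ge0$ and $T$, where $\omega$ is a constant multiple of some $\lambda_F^2$, such that
\begin{gather*}
c(\omega)=c(T)=1,\qquad c(R)\le\eps,\qquad c(\omega^2)\le C\delta,\\
s(\omega),\ s(R)\le4\delta,\qquad s(T)\le1-\gamma\delta,
\end{gather*}
and, for $m\in I+[0,L]$,
\begin{equation}\label{parity}
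|\iP(m)-T(m)+\mu(m)\omega(m)|\le R(m)+O\bigl(\sigma_0(m)^2L^{-B}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi$ be a smooth probability density supported in $[0,1]$, and put $c_0=\int\phi^2\ge1$. Let $\phi_1$ be smooth, with $0\le\phi_1\le c_0$, equal to $c_0$ on $(-\infty,1+\gamma]$ and to $0$ on $[1+2\gamma,\infty)$. Taking $\phi$ close to $1_{[0,1]}$ in $L^2$ and $\gamma$ small, we can arrange that $\int_0^\infty(\phi-\phi_1)^2\le\eps^2$. Put
\[
F(u)=\int_{u/\delta}^\infty\phi,\qquad F_1(u)=\int_{u/\delta}^\infty\phi_1,\qquad\kappa=\frac{c_0}\delta .
\]
Then $F(0)=1$, and $F_1(u)=a-\kappa u$ for $u\le(1+\gamma)\delta$, where $a=F_1(0)$. The function
\[
G(u)=F_1(1-u)-a+\kappa(1-u)
\]
vanishes for $u\ge1-(1+\gamma)\delta$, and $G'=-\kappa$ on $[0,\delta]$. Define
\[
\omega=\frac{\lambda_F^2}\kappa,\qquad T=\frac{\mu^2\lambda_G\lambda_F}\kappa,\qquad R=\frac{\eps\lambda_F^2+\eps^{-1}\lambda_{F-F_1}^2}{2\kappa}.
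\]
The assertions about sizes are clear. Since $\int F'^2=\int G'F'=\kappa$ and $\int(F'-F_1')^2\le\eps^2/\delta$, Lemma~\ref{L1} gives $c(\omega)=c(T)=1$ and $c(R)\le\eps$. By scaling, $c(\omega^2)$ is $\delta$ times a constant depending only on $\phi$.

If $m$ is not squarefree, the left side of \eqref{parity} vanishes. If $m$ is squarefree, pass to the complementary divisor $e=m/d$ and use $\log m=L+O(L^{-B})$. Since $F_1(1-u)=G(u)+a-\kappa+\kappa u$, this gives
\begin{align*}
\mu(m)\lambda_{F_1}(m)&=\sum_{e\mid m}\mu(e)F_1\Bigl(1-\frac{\log e}L\Bigr)+O(\sigma_0(m)L^{-B})\\
&=\lambda_G(m)-\kappa\,\iP(m)+O(\sigma_0(m)L^{-B}).
\end{align*}
Multiply by $\lambda_F(m)/\kappa$. As $\lambda_F(m)=1$ for prime $m$, and $|\lambda_F\lambda_{F-F_1}|/\kappa\le R$, we obtain \eqref{parity}.
\end{proof}

\subsection{The weights}

We use weights $\psi^2$ of Maynard--Tao type \cite{M,Pol}, where $\psi$ is a finite sum
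\[
\psi(n)=\sum_\alpha\prod_{h\in\cH}\lambda_{F_{\alpha,h}}(n+h),\qquad\sum_h\max\operatorname{supp}F_{\alpha,h}\le\tau\quad\text{for each }\alpha.
\]
For $A\subset\cH$, obtain $\psi_A$ from $\psi$ by replacing $\lambda_{F_{\alpha,h}}(n+h)$ by $F_{\alpha,h}(0)$ for each $h\in A$. Thus
\begin{equation}\label{same}
\psi(n)=\psi_A(n)\quad\text{if }P^-(n+h)>N^\tau\text{ for all }h\in A .
\end{equation}
On $[0,\infty)^K$ put $\Phi(t)=\sum_\alpha\prod_h(-F'_{\alpha,h}(t_h))$, and let
\[
Q_A=\int\Bigl(\int\Phi\,dt_A\Bigr)^2dt_{\cH\setminus A}.
\]
Expanding the square in Lemma~\ref{L1}(a) or (b) gives
\begin{equation}\label{mean}
\Bigl\la\psi_A^2\prod_{h\in A}D_h(n+h)\Bigr\ra=Q_A\prod_{h\in A}c(D_h)+o(1),
\end{equation}
provided that $2\tau+\sum_{h\in A}s(D_h)$ is less than $1$ or $\vartheta$, respectively.

\begin{lemma}\label{L3}
Let $\tau,b,\eps>0$. For every large $K$ the functions $F_{\alpha,h}$ can be chosen, independently of $N$ and of the values of the shifts, so that
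\[
(1-\eps)\beta^{|A|}\le Q_A\le(1+\eps)\beta^{|A|}\qquad(|A|\le3),\qquad\text{where }\beta=b/K .
\]
\end{lemma}

\begin{proof}
For $g(t)=t^{-1}1_{[1,M]}(t)$ we have $(\int g)^2/\int tg^2=\log M$. This ratio is unchanged when $g(t)$ is replaced by $a_1g(a_2t)$. So there is a bounded, compactly supported $g\ge0$ with
\[
\int g^2=1,\qquad\Bigl(\int g\Bigr)^2=b,\qquad\int tg^2<\frac\tau4 .
\]
First take $\Phi(t)=\prod_h\sqrt K\,g(Kt_h)$ when $\sum_ht_h\le\tau/2$, and $\Phi(t)=0$ otherwise. Without the cutoff we would have $Q_A=\beta^{|A|}$.

Let the $t_h$ be independent random variables with density $Kg(Kt)^2$. With the cutoff, $Q_A/\beta^{|A|}$ lies between $1$ and the probability that $\sum_{h\notin A}t_h\le\tau/2-O(1/K)$. This sum has mean less than $\tau/4$ and variance $O(1/K)$, so the probability tends to $1$.

Now fix a large $K$. Approximate $\Phi$ in $L^2$ by a finite sum of products of smooth functions of one variable, each product supported in a small box contained in $\sum t_h\le\tau$. On this bounded region each $Q_A$ is continuous in the $L^2$ norm. Integrating the factors gives the $F_{\alpha,h}$.
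\end{proof}

We also need Pintz's refinement of Gallagher's theorem on the singular series.

\begin{lemma}[{\cite[Lemma 4]{P}}]\label{L4}
If $H$ is large in terms of $K$ and $\cH\subset[1,H]$ is an admissible $K$-tuple, then $\sum_{1\le h\le H}\fS(\cH\cup\{h\})\le2H\,\fS(\cH)$.
\end{lemma}

\subsection{Proof of the Main Theorem}

The weights will be tuned so that $n+\cH$ seldom contains a prime, while each $n+\cH_i$ contains many almost primes.

\medskip\noindent\emph{Choice of parameters.} Let $\eps$ be small in terms of $\ell$, and take $\gamma$ and $C$ from Lemma~\ref{L2}. Choose $\delta_1<1/20$ with $C\delta_1\le\eps^2/\ell$, and put $\delta_{i+1}=\gamma\delta_i/8$ for $1\le i<\ell$. Let $\omega_i,R_i,T_i$ be the blocks belonging to $\delta_i$. Choose $\tau\le\gamma\delta_\ell/8$ so small that $c(A_\tau\omega_i)\le\eps$ for all $i$, and put $\vartheta=1-\gamma\delta_\ell/8$. Then for $1\le i<j\le\ell$
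\begin{equation}\label{room}
2\tau+s(T_j)<\vartheta,\qquad2\tau+s(T_i)+s(\omega_j)<\vartheta .
\end{equation}
Finally apply Lemma~\ref{L3} with $b=\eps$ and a large $K=k\ell$. Thus $k\beta=\eps/\ell$. Below, the constants implied in terms involving $\eps$ are absolute, and $N$ is so large that these terms absorb every $o(1)$.

\medskip\noindent\emph{Pairs of primes.} Let $i<j$, $h\in\cH_i$, $h'\in\cH_j$ and $A=\{h,h'\}$. For functions $D,D'$ write
\[
[D,D']=\la\psi_A^2D(n+h)D'(n+h')\ra .
\]
Apply \eqref{parity} with $\delta_j$ at $n+h'$. By \eqref{mean} and \eqref{room} we have $[\iP,T_j]=Q_A+o(1)$ and $[\iP,R_j]\ll\eps\beta^2$. Hence
\[
[\iP,\iP]=\beta^2-[\iP,\mu\omega_j]+O(\eps\beta^2).
\]
Next apply \eqref{parity} with $\delta_i$ at $n+h$. By Lemma~\ref{L1}(c) and \eqref{room} we have $[T_i,\mu\omega_j]=o(1)$, while $[R_i,\omega_j]\ll\eps\beta^2$. Therefore
\[
[\iP,\iP]=\beta^2+[\mu\omega_i,\mu\omega_j]+O(\eps\beta^2).
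\]
Let $u_i(m)=\mu(m)\omega_i(m)$ if $P^-(m)>N^\tau$, and $u_i(m)=0$ otherwise. Replacing $\mu\omega_i,\mu\omega_j$ by $u_i,u_j$ costs at most
\[
[A_\tau\omega_i,\omega_j]+[\omega_i,A_\tau\omega_j]\ll\eps\beta^2 .
\]
After that, \eqref{same} lets us replace $\psi_A$ by $\psi$ on both sides. Put
\begin{equation}\label{PU}
P_i(n)=\frac1{k\beta}\sum_{h\in\cH_i}\iP(n+h),\qquad U_i(n)=\frac1{k\beta}\sum_{h\in\cH_i}u_i(n+h).
\end{equation}
Summing over $h$ and $h'$ gives
\begin{equation}\label{gram}
\la\psi^2P_iP_j\ra=1+\la\psi^2U_iU_j\ra+O(\eps)\qquad(i\ne j).
\end{equation}

\medskip\noindent\emph{The odd cycle.} Write $\|U\|^2=\la\psi^2U^2\ra$. Use \eqref{same} and $|u_i|\le\omega_i$, and apply \eqref{mean} separately to the terms $h\ne h'$ and $h=h'$. This gives
\begin{equation}\label{norm}
\|U_i\|^2\le(1+\eps)\frac{k^2\beta^2+k\beta\,C\delta_i}{(k\beta)^2}+o(1)\le1+O(\eps).
\end{equation}
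Put $\Delta=1/(10\ell^2)$, and suppose that $\la\psi^2P_iP_{i+1}\ra\le\Delta$ for every $i\bmod\ell$. Then \eqref{gram} and \eqref{norm} give $\|U_i+U_{i+1}\|^2\le2\Delta+O(\eps)$. Since $\ell$ is odd,
\[
2U_1=\sum_{i=1}^\ell(-1)^{i-1}(U_i+U_{i+1}).
\]
So $\|U_1\|\le1/4$ if $\eps$ is small enough. Then \eqref{gram}, \eqref{norm} and Cauchy's inequality give $\la\psi^2P_1P_2\ra\ge3/4-O(\eps)$, a contradiction. Consequently some link $\{h,h'\}$ satisfies
\begin{equation}\label{link}
\la\psi^2\,\iP(n+h)\iP(n+h')\ra\ge\Delta\beta^2 .
\end{equation}

\medskip\noindent\emph{Consecutive primes.} As in \cite{P}, we remove some values of $n$ from \eqref{link}. Fix a smooth $F_*$ supported in $[0,1/10]$ with $F_*(0)=1$. Then $\iP\le\lambda_{F_*}^2$ in our range, and $C_*=c(\lambda_{F_*}^2)$ is an absolute constant.

First remove the $n$ for which $n+h''$ is prime for a third $h''\in\cH$. By \eqref{same} and \eqref{mean}, with all three primes majorized, they contribute at most $2KC_*^3\beta^3=2C_*^3\eps\beta^2$.

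Next remove the $n$ for which some element of $n+\cH$ has a prime factor at most $N^{\tau'}$. They contribute at most $\sum_{h''\in\cH}\la\psi^2A_{\tau'}(n+h'')\ra=O_\psi(\tau')+o(1)$.

Last, remove the remaining $n$ for which $n+h''$ is prime for some $h''\in[1,\eta L]\setminus\cH$. For such an $n$ the set $\cH\cup\{h''\}$ is admissible, because none of the numbers concerned has a small prime factor. Apply Lemma~\ref{L1}(a) to this $(K+1)$-tuple, again using \eqref{same} and majorizing the three primes. By Lemma~\ref{L4}, the contribution is at most
\[
2C_*^3\beta^2\sum_{h''\le\eta L}\frac{\fS(\cH\cup\{h''\})}{L\,\fS(\cH)}\le4C_*^3\eta\beta^2 .
\]

If $\eps$, and afterwards $\tau'$ and $\eta$, are small enough, each of these three contributions is at most $\Delta\beta^2/4$. For every remaining $n$, the numbers $n+h$ and $n+h'$ are consecutive primes. Also each element of $n+\cH$ has $O(1/\tau')$ prime factors, so $\psi(n)\ll_\ell1$. Hence there are $\gg_\ell|I|/L^K$ such $n$ in $I$. Adding up over disjoint intervals of this type which cover at least half of $(N,2N]$ proves the Main Theorem. \qed

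\section{Polignac numbers}

We must find an admissible odd cycle all of whose links have exceptional length. A long progression with a common difference $d$ is inadmissible unless $d$ is divisible by all small primes. We avoid this difficulty with a path that goes back and forth between two residue classes.

We use two standard combinatorial results.
\begin{itemize}
\item \emph{Removal lemma} \cite{AS}. A directed graph with $O(M)$ vertices and $\gg M^2$ edge-disjoint directed cycles of a fixed length $t\ge3$ has $\gg M^t$ directed cycles of that length.
\item \emph{Box theorem} \cite{E}. Given $\ell$, $K$ and $c>0$, every subset of density at least $c$ in a product of $\ell$ sufficiently large finite sets contains a product of $\ell$ sets of size $K$.
\end{itemize}

\begin{lemma}\label{L5}
Let $m\ge2$. Let $S$ be a set of positive even integers with $d^*(S)>1/m$ and $d^*(S\cap q_m\mathbb Z)>0$. Then there is an odd $\ell$ with $5\le\ell\le4\,m!+1$ such that, for every $k$, some $(\ell,k)$-cycle has the lengths of all its links in $S$.
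\end{lemma}

\begin{proof}
Write $W=W_m$. The implied constants depend only on $m$ and $S$.

For arbitrarily large $M$ there is an interval $\mathcal V$ of $M$ positive integers such that $q_mv\in S$ for $\gg M$ elements $v\in\mathcal V$. Put $Y=WM+q_m\max\mathcal V$. Since $d^*(S)>1/m$, there is a finite progression $\mathcal J$ with difference $W$ such that $|\mathcal J|\ge2mY$ and $S'=S\cap\mathcal J$ has more than $|\mathcal J|/m$ elements. The elements of $\mathcal J$ are even. Let
\[
\mathcal J^+=\mathcal J+(W\mathbb Z\cap[0,Y]),\qquad\text{so that}\quad|\mathcal J^+|\le\Bigl(1+\frac1{2m}\Bigr)|\mathcal J| .
\]
Call an integer $t$ \emph{popular} if $|S'\cap(S'+t)|\ge|\mathcal J|/(m^2(m+1))$.

For $v\in\mathcal V$, the $m+1$ sets $S'+jWv$ $(0\le j\le m)$ lie in $\mathcal J^+$, and their sizes add up to more than $(1+1/m)|\mathcal J|$. So the sizes of their pairwise intersections add up to at least $|\mathcal J|/(2m)$. Hence $jWv$ is popular for some $1\le j\le m$.

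Passing to a subsequence of the $M$, we can therefore fix $j$ so that
\begin{equation}\label{goodv}
jWv\text{ is popular and }q_mv\in S
\end{equation}
for $\gg M$ elements $v\in\mathcal V$. Put $r=2\,m!/j\ge2$ and $\ell=2r+1$. Note that $r\cdot jWv=q_mv$.

Form a directed graph on disjoint copies of the sets
\[
X_i=\{W(u+ijv):1\le u\le M,\ v\in\mathcal V\}\subset[1,Y]\qquad(0\le i\le r),
\]
each of which has $\asymp M$ elements. For $i<r$, join $x_i\in X_i$ to $x_{i+1}\in X_{i+1}$ if $x_{i+1}-x_i$ is popular. Join $x_r\in X_r$ to $x_0\in X_0$ if $x_r-x_0\in S$.

Every $u\le M$ and every $v$ satisfying \eqref{goodv} give a cycle $x_i=W(u+ijv)$. Any one of its edges determines $u$ and $v$, so these $\gg M^2$ cycles are edge-disjoint. By the removal lemma there are $\gg M^{r+1}$ cycles $(x_0,\dots,x_r)$ with $x_i\in X_i$.

For each such cycle and each $i<r$, popularity gives $\gg|\mathcal J^+|$ elements $y_i\in\mathcal J^+$ with $y_i-x_i\in S$ and $y_i-x_{i+1}\in S$. Thus a proportion $\gg1$ of all the tuples
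\[
(x_0,y_0,x_1,y_1,\dots,y_{r-1},x_r)\in X_0\times\mathcal J^+\times X_1\times\dots\times\mathcal J^+\times X_r
\]
have all the distances between cyclically adjacent entries in $S$.

Given $k$, put $K=k\ell$. Keep only the tuples in the most frequent residue pattern modulo $\prod_{p\le K}p$. Their proportion is bounded below independently of $M$. For large $M$, the box theorem gives a product of $\ell$ sets of size $K$ consisting of such tuples. Choose pairwise disjoint $k$-element subsets $\cH_1,\dots,\cH_\ell$ of these sets.

It remains to check that their union is admissible. All its elements are even. It occupies at most two classes modulo $W$, which deals with the odd primes $p\le4\,m!+1$. Modulo a prime $p$ with $4\,m!+1<p\le K$, it occupies at most $\ell<p$ classes. Primes $p>K$ impose no condition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $\vartheta_m$ be the largest of the levels in the Main Theorem for odd $\ell\le4\,m!+1$. Let $S$ be the set of positive even numbers which are not Polignac numbers. If (i) and (ii) both fail, Lemma~\ref{L5} gives an $(\ell,k)$-cycle, with $k$ as in the Main Theorem, whose links all have lengths in $S$. Apply the Main Theorem to this fixed cycle and let $N\to\infty$. One of the finitely many links gives consecutive primes infinitely often, so its length is not in $S$. This is a contradiction.
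\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
With the same $S$, take $q=2$ if $d^*(S)=0$. Otherwise choose $m$ with $d^*(S)>1/m$ and take $q=q_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
By the two preceding proofs, it suffices to show the following under EH. For each odd $\ell\ge3$ there is $k$ such that every $(\ell,k)$-cycle has infinitely many translates with primes at both ends of a link. For this we use the second moment argument of \cite{BFM}.

Let $\eps$ be small in terms of $\ell$. For small $\tau$ there is a smooth $F$ supported in $[0,1/2-2\tau]$ with $F(0)=1$ and $\int F'^2\le2+\eps$. Apply Lemma~\ref{L3} with $b=\ell/\eps$, so that $k\beta=1/\eps$, and define $P_i$ by \eqref{PU}. In each off-diagonal term of $P_i^2$, majorize one of the two primes by $\lambda_F^2$. Then \eqref{same} and \eqref{mean} give
\[
\la\psi^2\ra=1+O(\eps),\qquad\la\psi^2P_i\ra=1+O(\eps),\qquad\la\psi^2P_i^2\ra\le2+O(\eps).
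\]
By Cauchy's inequality, $\la\psi^21_{P_i>0}\ra\ge1/2-O(\eps)$. Summing over $i$, we find $n\in I$ such that $P_i(n)>0$ for more than $(\ell-1)/2$ indices $i$. Two of these indices are adjacent modulo $\ell$.
\end{proof}

\section{Limit points of normalized gaps}

\begin{proof}[Proof of Theorem~\ref{T4}]
Since $J_f$ is closed in $[0,\infty]$, it suffices to find a point of $J_f$ within $\eps$ of $\alpha$, for any given $\alpha,\eps>0$. Let $\nu\to\infty$ along a sequence on which $f(\nu)/\log\nu$ tends to a limit $\rho\in[0,1]$, and put $N=p_\nu$. If $N<p_n\le3N$, then $\nu\le n\le4\nu$ for large $\nu$, and so $f(n)\sim f(\nu)$.

If $\rho>0$, then $f(n)\sim\rho\log p_n$ for these $n$, and Theorem~\ref{C} gives the result.

Suppose that $\rho=0$. Choose an integer $a>\alpha/\eps$. Starting from $0$, take $a$ steps of length $\alpha(a+1)/a$ to the right, and then $a+1$ steps of length $\alpha$ to the left. This is a closed walk of odd length $\ell=2a+1$. Its vertices $\alpha_1,\dots,\alpha_\ell\ge0$ are distinct, because $a$ and $a+1$ are coprime.

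Take $k$ and $\eta$ from the Main Theorem. Let $\cH_i$ consist of the first $k$ multiples of $\prod_{p\le k\ell}p$ which exceed $\alpha_if(\nu)$. Since $f(\nu)\to\infty$, these sets form an $(\ell,k)$-cycle for large $\nu$. Since $\rho=0$, it lies in $[1,\eta\log N]$. Each link has length $\alpha f(\nu)+O(1)$ or $(\alpha+\alpha/a)f(\nu)+O(1)$. By the Main Theorem, $J_f$ contains $\alpha$ or $\alpha+\alpha/a$.
\end{proof}

\section{Long arithmetic progressions of pairs of consecutive primes}

We use Pintz's form of the Green--Tao theorem, on which Section~7 of \cite{P} also rests.

\begin{lemma}[{\cite[Theorem 5]{P10}}]\label{L6}
Let $\cH$ be a fixed admissible $K$-tuple and let $c>0$. Suppose that every element $n$ of a set $\mathcal A$ satisfies $P^-(n+h)\ge n^c$ for all $h\in\cH$, and that $|\mathcal A\cap[1,X]|\gg X/(\log X)^K$ for all large $X$. Then $\mathcal A$ contains arbitrarily long arithmetic progressions.
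\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T5}]
Let $S$ be the set of positive even $d$ for which $\{p_n:d_n=d\}$ does not contain arbitrarily long progressions. If $d^*(S)=0$, take $q=2$. Otherwise choose $m$ with $d^*(S)>1/m$. We claim that $d^*(S\cap q_m\mathbb Z)=0$.

If not, Lemma~\ref{L5} gives a cycle to which the Main Theorem applies and whose links all have lengths in $S$. By Lemma~\ref{L6}, the integers $n$ satisfying (i) and (ii) of the Main Theorem contain arbitrarily long progressions. Colour each such $n$ by a link for which (ii) holds. By van der Waerden's theorem, one colour contains arbitrarily long progressions. The length of that link is not in $S$, a contradiction.
\end{proof}

\section{Can the factor $q$ or the hypothesis be removed?}

The integer $q$ is ineffective, because $m$ depends on the unknown density of the exceptions. We do not expect these methods to give $q=2$, for the following heuristic reason. Let $\chi$ be the nonprincipal character modulo $4$. Nothing used above excludes the possibility that $\mu(n)\mu(n+h)=\chi(n)\chi(n+h)$ for nearly all close pairs of almost primes. In that case the right side of \eqref{gram} would be nearly zero for differences $h\equiv2\pmod4$.

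The levels $\vartheta_m$ supplied by the proof tend to $1$. A longer cycle requires \eqref{gram} with a smaller error, and Lemma~\ref{L2} provides this only with divisor sums of size closer to $1$. So the Bombieri--Vinogradov theorem cannot take the place of our hypothesis in this argument, and Theorems~\ref{T1}--\ref{T5} remain conditional.

\end{document}
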